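\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Roman{ass}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\DRE}{\varphi_\gamma^{\textsc{dr}}}
\newcommand{\Gin}{G_{\rm in}}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\minimize}{minimize}

\title[Nonconvex optimization in fixed dimension]{Oracle complexity of nonconvex optimization in fixed dimension: Gradient descent, DRS and ADMM are optimal in eight variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

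\begin{document}

\begin{abstract}
Quasi-Newton directions greatly speed up the Douglas-Rachford splitting (DRS) and the ADMM in practice, yet on nonconvex problems their global guarantee remains the \(O(\varepsilon^{-2})\) bound of the plain iterations.
The known matching lower bounds do not explain this, because their instances have more variables than the algorithm has oracle calls.
We show that eight variables suffice.
On \(\R^8\), every randomized algorithm needs \(\Omega(L\Delta\varepsilon^{-2})\) calls to find an \(\varepsilon\)-stationary point of an \(L\)-smooth function with initial gap \(\Delta\), even if each call returns all derivatives.
The same instances give \(\Omega(\varepsilon^{-(p+1)/p})\) for functions with Lipschitz \(p\)-th derivative, and \(\Omega(\kappa)\) for halving the gap of a Polyak-\L ojasiewicz function with condition number \(\kappa\).
All these bounds are tight up to constant factors.
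Consequently, no choice of update directions improves the worst-case complexity of nonconvex DRS and ADMM or removes their dependence on the conditioning.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Douglas-Rachford splitting} (DRS) is now routinely applied to nonconvex problems of the form
\begin{equation}\label{eq:P}
	\minimize_{s\in\R^d}\ \varphi(s)\equiv\varphi_1(s)+\varphi_2(s).
\end{equation}
With stepsize \(\gamma>0\) and relaxation \(\lambda\in(0,2)\), it iterates
\[\tag{DRS}
	u\in\prox_{\gamma\varphi_1}(s),\qquad
	v\in\prox_{\gamma\varphi_2}(2u-s),\qquad
	s^+=s+\lambda(v-u),
\]
and the \emph{alternating direction method of multipliers} (ADMM) is the same method in other variables \cite{TP}.
Both slow down on ill-conditioned problems.
Themelis, Stella and Patrinos \cite{TSP} therefore combined them with quasi-Newton directions, by means of a linesearch that needs no further oracle.
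The resulting algorithms converge superlinearly near nondegenerate minima, and in experiments they are far less sensitive to conditioning.
Their global guarantee, however, is that of the plain iteration: an \(\varepsilon\)-stationary point is found in \(O(\varepsilon^{-2})\) steps.
Can some choice of directions, or any other use of the same oracle, improve this bound?

The question already arises for the smooth problem
\begin{equation}\label{eq:S}
	\text{find }x\in\R^d\text{ such that }\|\nabla f(x)\|\leq\varepsilon,
\end{equation}
where \(\nabla f\) is \(L\)-Lipschitz and \(f(0)-\inf f\leq\Delta\).
Gradient descent solves \eqref{eq:S} in \(O(L\Delta\varepsilon^{-2})\) steps.
Carmon, Duchi, Hinder and Sidford \cite{CDHS} proved that no algorithm does better, provided that \(d\) grows with \(1/\varepsilon\).
Their instances have more variables than the algorithm has oracle calls, so a quasi-Newton method is stopped before it can sample the curvature in every direction.
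Nothing follows for runs that are long compared with the dimension.

For convex problems that regime is entirely different, as cutting-plane methods need only \(O(d\log(1/\varepsilon))\) calls \cite{NY}.
For \eqref{eq:S}, gradient descent can be beaten when \(d\leq2\) \cite{CBS,HZ}.
For each fixed \(d\geq3\), the best bounds that we know of are \(\Omega(\varepsilon^{-1})\) and \(O(\varepsilon^{-2})\).

\subsection{Contributions}

We close this gap for all \(d\geq8\).
The following results hold for arbitrary randomized algorithms, with no limit on memory or computation and with no logarithmic loss.
\begin{itemize}[leftmargin=*]
\item
	Problem \eqref{eq:S} requires \(\Omega(L\Delta\varepsilon^{-2})\) oracle calls, even if each call returns all derivatives.
	If the \(p\)-th derivative is \(L\)-Lipschitz instead, the bound is \(\Omega(\Delta L^{1/p}\varepsilon^{-(p+1)/p})\) (Theorem \ref{thm:stat}).
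	Thus gradient descent, cubic regularization and its higher-order versions are all optimal in dimension eight.
\item
	Halving the gap of a Polyak-\L ojasiewicz function with condition number \(\kappa\) requires \(\Omega(\kappa)\) calls (Theorem \ref{thm:PL}).
\item
	The same bounds hold for the proximal oracle of DRS and ADMM (Theorem \ref{thm:DRS}).
	The global bound of \cite{TSP} therefore cannot be improved by any choice of directions, and robustness to ill conditioning cannot be guaranteed on nonconvex problems.
\end{itemize}
The constants in the lower bounds depend only on \(p\).
They are extremely small, and we have made no attempt to optimize them.

\subsection{Paper organization}

The rest of this section outlines the construction, reviews earlier work and fixes the notation.
Section \ref{sec:blocks} describes the oracles and proves two lemmas on elementary functions.
Section \ref{sec:hard} assembles these functions into the hard instances.
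The lower bounds are proved in Section \ref{sec:results}, with one auxiliary result deferred to Appendix \ref{sec:app}.
Section \ref{sec:concl} lists what remains open.

\subsection{Methodology overview}

Rescale \eqref{eq:S} so that \(L\) and \(\varepsilon\) are of order one and the gap is a large number \(T\).
The goal is to force \(\Omega(T)\) calls.
Write \(x=(t,w)\in\R\times\R^7\) and think of \(t\) as time.
The instance increases with \(t\) everywhere except in a randomly placed tube, along which it decreases with slope one.
Its only nearly stationary points lie at the far end of the tube.

One tube is not enough.
By smoothness, a valley of depth \(T\) has width at least of order \(\sqrt T\), so an algorithm can follow it with steps of that length.
This gives no more than \(\sqrt T\sim\varepsilon^{-1}\) calls.

To prevent long steps, we let the tube widen periodically into a \emph{room}.
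The floor of the room turns uphill, except along a much thinner tube.
The room is then \emph{sealed}: its floor rises uniformly to the outside level, leaving only a hole where the thin tube ends.
The hole moves to a new random location and widens into the next room.
Neither the hole nor the next room is likely to be found by sampling, so the algorithm has to follow the thin tube.

The thin tube only carries the depth gained within one room, which is why it can be thin.
It is itself made of smaller rooms, and after \(O(\log\log T)\) levels the tubes have constant width.
All levels use the same eight coordinates.
The fractions of time lost at the various levels are summable, so no logarithmic factor appears.

\subsection{Connections with previous work}

The study of stationary points in fixed dimension goes back to Vavasis \cite{Vav}, who worked on the unit cube.
He proved a lower bound of order \(\varepsilon^{-1/2}\) for deterministic methods in the plane, and Bubeck and Mikulincer \cite{BM} extended it to randomized methods up to a logarithmic factor.
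Both papers also beat gradient descent on the cube in every fixed dimension.
Theorem \ref{thm:stat} shows that no such improvement is possible on the whole space.

For the unconstrained problem \eqref{eq:S}, Chewi, Bubeck and Salim \cite{CBS} settled the case \(d=1\).
They obtain \(\Omega(\varepsilon^{-2})\) for deterministic methods that see no function values, while with function values logarithmically many calls suffice.
Hollender and Zampetakis \cite{HZ} proved that the complexity in the plane is \(\Theta(\varepsilon^{-1})\).
The low-dimensional examples of Cartis, Gould and Toint \cite{CGT} attain \(\varepsilon^{-2}\), up to an arbitrarily small loss in the exponent, but are tailored to specific algorithms.
The bounds of \cite{CDHS}, and those of Yue, Fang and Lin \cite{YFL} for Polyak-\L ojasiewicz functions, apply to all first-order algorithms but need growing dimension.

For quasi-Newton methods, global rates are available under convexity \cite{JJM,DJYZ}, including rates that are eventually independent of the condition number \cite{JJM}.
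Without convexity, BFGS and L-BFGS may fail to converge \cite{Diao}.
Limits on memory are known to increase the oracle complexity of convex problems \cite{Bla,MNS}.
Our bounds are not tied to a method or to a memory limit.

Several ingredients below are borrowed.
Hiding a descending path in a landscape that drains back to its start is the standard device for local search \cite{Ald,Vav,HY,BM,HZ}.
Comparing an algorithm with a run in which hidden parts of the function are deleted is also standard \cite{WS,CDHS}.
Nested instances, in which each outer step requires solving an inner problem, appear in a different setting in \cite{Bla}.
The new element is the recursion of rooms and sealings, which nests the hidden paths without adding variables.

\subsection{Notation and known facts}

Norms are Euclidean, and \(\|\nabla^if\|\) is the operator norm of the \(i\)-th derivative.
We write \(B(z,r)\) for a closed ball and \(\partial\varphi\) for the limiting subdifferential.
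The set \(\prox_{\gamma g}(s)\) consists of the minimizers of \(g+\frac1{2\gamma}\|\cdot-s\|^2\).
A constant is \emph{universal} if it depends on none of the data.
A function \(\varphi\) satisfies the Polyak-\L ojasiewicz inequality with constant \(\mu>0\), or is \emph{\(\mu\)-PL}, if
\[
	\dist(0,\partial\varphi(x))^2\geq2\mu(\varphi(x)-\min\varphi)\quad\text{for all }x.
\]

If \(\nabla^pf\) is \(L\)-Lipschitz, then \(p\)-th order regularization solves \eqref{eq:S} in \(O(\Delta L^{1/p}\varepsilon^{-(p+1)/p})\) calls \cite{NP,BGMST}.
If \(\nabla f\) is \(L\)-Lipschitz and \(f\) is \(\mu\)-PL, then gradient descent halves the gap in \(O(L/\mu)\) steps \cite{Pol}.
These facts, and Fact \ref{fact:DRS} below, serve only to show that our lower bounds are tight.

\section{The building blocks: oracles and walls}\label{sec:blocks}

\subsection{Oracles}

An \emph{algorithm} chooses each query point, and finally an output \(\hat x\), as a measurable function of the previous answers and of a random seed.
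At a point \(x\), the \emph{first-order oracle} returns \(f(x)\) and \(\nabla f(x)\), and the \emph{full oracle} returns \(\nabla^if(x)\) for all \(i\geq0\).
For problem \eqref{eq:P} and a fixed stepsize \(\gamma\), the \emph{proximal oracle} returns an element of \(\prox_{\gamma\varphi_j}(s)\), together with the value of \(\varphi_j\) there, for a chosen \(j\in\{1,2\}\) and \(s\in\R^d\).
This is all that DRS uses.
It is also all that ADMM with penalty \(1/\gamma\) uses, when \eqref{eq:P} is written with a consensus constraint.

\begin{ass}[Requirements for DRS]\label{ass:DRS}
In problem \eqref{eq:P}, \(\varphi_1\) has \(L\)-Lipschitz gradient, \(\varphi_2\) is proper and lower semicontinuous, and \(\varphi\) has a minimizer.
\end{ass}

Progress is measured by the Douglas-Rachford envelope
\[
	\DRE(s)=\varphi_1(u)+\varphi_2(v)+\tfrac1\gamma\langle s-u,v-u\rangle+\tfrac1{2\gamma}\|v-u\|^2,
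\]
where \(u\) and \(v\) are as in (DRS).

\begin{fact}[{\cite{TP} and \cite[\S4 and App.~A]{TSP}}]\label{fact:DRS}
Suppose that Assumption \ref{ass:DRS} holds and \(\gamma L<1-\lambda/2\).
There is \(c>0\), depending only on \(\gamma L\) and \(\lambda\), such that
\[
	\DRE(s^+)\leq\DRE(s)-\tfrac c\gamma\|u-v\|^2.
\]
The linesearch of \cite{TSP} enforces such an inequality for arbitrary directions.
Moreover,
\[
	\varphi(v)\leq\DRE(s)\leq\varphi(v)+\tfrac1\gamma\|u-v\|^2
	\quad\text{and}\quad
	\dist(0,\partial\varphi(v))\leq\tfrac2\gamma\|u-v\|.
\]
\end{fact}

Let \(\Delta=\DRE(s^0)-\min\varphi\).
By Fact \ref{fact:DRS}, an \(\varepsilon\)-stationary point is found in \(O(\Delta/(\gamma\varepsilon^2))\) iterations.
If \(\varphi\) is \(\mu\)-PL, each iteration multiplies the gap \(\DRE(s)-\min\varphi\) by at most \(1-c\gamma\mu/(2+\gamma\mu)\).

\subsection{Walls}

Let \(\sigma\in C^\infty(\R)\) be equal to \(0\) on \((-\infty,0]\), to \(1\) on \([1,\infty)\), and to
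\(
	\bigl(1+e^{1/\tau-1/(1-\tau)}\bigr)^{-1}
\)
for \(\tau\in(0,1)\).
On this interval \(\sigma'=\sigma(1-\sigma)(\tau^{-2}+(1-\tau)^{-2})\), so \(\sigma'\geq8\sigma(1-\sigma)\) everywhere.
For \(z\in\R^7\) and \(r>0\), define the bump
\[
	b_{z,r}(w)=1-\sigma\bigl(\|w-z\|/r-1\bigr).
\]
It equals \(1\) on \(B(z,r)\), vanishes when \(\|w-z\|\geq2r\), and satisfies
\begin{equation}\label{eq:steep}
	\|\nabla b_{z,r}\|\geq\tfrac8r\,b_{z,r}(1-b_{z,r}).
\end{equation}
A \emph{wall} of height \(h\), center \(z\) and radius \(r\) is a function \((t,w)\mapsto h(t)b_{z(t),r(t)}(w)\), where \(h,z,r\) are \(C^\infty\) on an interval.
The first lemma says that a wall is smooth if its height is at most the square of its radius and it moves at bounded speed.

\begin{lem}[Smoothness of a wall]\label{lem:smooth}
Suppose that \(r\geq1\) and that, for some constants \(A_j\),
\[
	|h^{(j)}|\leq A_jr^{2-j}\quad(j\geq0),
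	\qquad
	\|z^{(j)}\|+|r^{(j)}|\leq A_jr^{1-j}\quad(j\geq1).
\]
Then for each \(i\geq2\) the \(i\)-th derivative of the wall is bounded by a constant that depends only on \(i\) and \(A_0,\dots,A_i\).
\end{lem}
\begin{proof}
Call the wall \(g\), fix \(t_0\), and let \(\rho=r(t_0)\).
The function
\[
	\tilde g(\tau,y)=\rho^{-2}g(t_0+\rho\tau,\,z(t_0)+\rho y)
\]
is again a wall.
At \(\tau=0\) its center is \(0\), its radius is \(1\), and the derivatives of its height, center and radius are bounded by the \(A_j\).
Since \(b_{0,1}\) is smooth and compactly supported, \(\nabla^i\tilde g(0,\cdot)\) is bounded as claimed.
Finally, \(\nabla^ig=\rho^{2-i}\nabla^i\tilde g\) at corresponding points, and \(\rho\geq1\).
\end{proof}

The second lemma treats a fixed outer wall with a moving inner wall.
The function \(t-G\) below has slope \(-1\) inside the inner wall and slope at least \(+1\) outside it.
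The sign changes where the wall is steep.

\begin{lem}[Absence of stationary points]\label{lem:nostat}
Let \(G(t,w)=a(t)b_{0,R}(w)+h(t)b_{z(t),r(t)}(w)\), and suppose that at every \(t\)
\begin{enumerate}
\item \(a\geq0\), \(a'\leq0\) and \(a'+h'=2\);
\item either \(z=0\) and \(r\leq R\), or \(\|z\|+2r\leq R\);
\item \(\|z'\|+2|r'|\leq A\) and \((2+|a'|)r\leq Ah\), for a constant \(A>0\).
\end{enumerate}
Then \(\|\nabla(t-G)\|\geq1/(2+2A)\) everywhere.
\end{lem}
\begin{proof}
Write \(b_0\) and \(b_1\) for the outer and the inner bump, and let \(\eta=\|\nabla(t-G)\|\).
By (ii), \(b_1\leq b_0\) and \(\langle\nabla_wb_0,\nabla_wb_1\rangle\geq0\).
With \eqref{eq:steep} this gives
\begin{equation}\label{eq:eta}
	\eta\geq h\|\nabla_wb_1\|\geq\tfrac{8h}r\,b_1(1-b_1).
\end{equation}
By (i),
\[
	\partial_t(t-G)=D-h\,\partial_tb_1,
	\qquad
	D=1-2b_1+|a'|(b_0-b_1).
\]
Since \(|\partial_tb_1|\leq(\|z'\|+2|r'|)\|\nabla_wb_1\|\), we have \(|D|\leq(1+A)\eta\).

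If \(b_1\leq1/4\), then \(D\geq1/2\) and the claim follows.
Otherwise \eqref{eq:eta} gives \(1-b_1\leq r\eta/(2h)\), so
\[
	D\leq-1+(2+|a'|)(1-b_1)\leq-1+A\eta/2.
\]
Hence \(1\leq(1+3A/2)\eta\), and the claim follows again.
\end{proof}

\section{The hard instances}\label{sec:hard}

\subsection{Choice of scales}

A room of level \(k\) will have radius \(R_k\) and length \(T_k\).
Three requirements compete:
\begin{itemize}[leftmargin=*]
\item the hole left by a room of level \(k-1\) has radius \(R_{k-2}\) and must carry a depth of order \(T_k\), so \(R_{k-2}^2\gtrsim T_k\);
\item moving it across the enclosing room must take little time, so \(R_k\ll T_{k-1}\);
\item a room of level \(k-1\) must be hard to hit, so \((R_k/R_{k-1})^{d-1}\gg T_k\).
\end{itemize}
All three can be met when \(d-1=7\).

Let \(\bar T\) be a large universal constant.
Given \(T\geq\bar T^{5/4}\), let \(J\geq1\) be the integer for which \(T_0=T^{(4/5)^J}\) lies in \([\bar T,\bar T^{5/4})\).
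For \(k\geq-1\) set
\[
	T_k=T_0^{(5/4)^k},\qquad R_k=T_k^{0.79},
\]
so that \(T_J=T\).
Let \(N_0=1\), and for \(k\geq1\) set
\[
	n_k=\Bigl\lfloor\frac{T_k-2R_{k+1}}{T_{k-1}+R_k}\Bigr\rfloor,\qquad
	N_k=n_kN_{k-1},
\]
\[
	S_k=T_k-R_k-n_k(T_{k-1}+R_k),\qquad
	\pi_k=\Bigl(\frac{10R_{k-1}}{R_k}\Bigr)^7.
\]

\begin{lem}[Separation of scales]\label{lem:scales}
If \(\bar T\) is large enough, the following hold.
\begin{enumerate}
\item For \(k\geq0\): \(10R_{k-1}\leq R_k\), \ \(5T_{k+1}\leq R_{k-1}^2\), \ and \(T_{k+1}R_{k-1}\leq T_kR_{k+1}\).
\item For \(k\geq1\): \(n_k\geq1\) and \(R_{k+1}\leq S_k\leq T_k/2\).
\item \(N_J\geq T/(2T_0)\) and \(\sum_{k\geq1}N_k\pi_k\leq1/20\).
\end{enumerate}
\end{lem}
\begin{proof}
In terms of \(T_k\),
\[
	T_{k+1}=T_k^{1.25},\quad
	R_{k+1}=T_k^{0.9875},\quad
	T_{k-1}=T_k^{0.8},\quad
	R_k=T_k^{0.79},\quad
	R_{k-1}=T_k^{0.632}.
\]
Comparing exponents gives (i).
It also gives (ii), because \(2R_{k+1}-R_k\leq S_k\leq2R_{k+1}+T_{k-1}\).
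Next,
\[
	(1-5T_k^{-0.01})\frac{T_k}{T_{k-1}}\leq n_k\leq\frac{T_k}{T_{k-1}},
\]
and so \(N_k\leq T_k\) and \(N_k\pi_k\leq10^7T_k^{-0.106}\).
Assertion (iii) follows, since \(\sum_{k\geq1}T_k^{-0.01}\to0\) as \(\bar T\to\infty\).
\end{proof}

We fix such a \(\bar T\) from now on.

\subsection{The recursive valley}

For \(k\geq0\) and an initial depth \(H\in[R_k,3T_{k+1}]\), we define a random function \(G_k^H\) on \([0,T_k]\times\R^7\) and a random point \(e\in\R^7\), its \emph{exit}.
Both are determined by random \emph{data} whose law does not depend on \(H\).
The function \(G_k^H\) is the depth of the valley below the plane of slope \(+1\).

\begin{defin}[Valley of level \(k\)]\label{def:valley}
At level \(0\) there are no data, \(e=0\), and
\[
	G_0^H(t,w)=(H+2t)\,b_{0,r(t)}(w),\qquad r(t)=R_0+(R_{-1}-R_0)\sigma(t/T_0).
\]
At level \(k\geq1\), let \(n=n_k\).
The data are points \(z_1,\dots,z_n\), uniform in \(B(0,R_k/2)\), and copies \(\omega_1,\dots,\omega_n\) of the data of level \(k-1\), all independent.
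Let \(\xi_i\) be the exit determined by \(\omega_i\), and set \(z_0=0\) and \(e=z_n\).

Divide \([0,T_k]\) into consecutive phases in the order
\[
	\text{opening, room \(1\), transfer \(1\), \dots, room \(n\), transfer \(n\), sealing.}
\]
In a phase that starts at \(t_0\) and has length \(\ell\), put \(\vartheta=\sigma((t-t_0)/\ell)\).
Then
\[
	G_k^H(t,w)=a(t)\,b_{0,R_k}(w)+\Gin(t,w),
\]
where \(a=H-R_k\) before the sealing, \(a=(1-\vartheta)(H-R_k)\) during it, and \(\Gin\) is as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\toprule
phase & length & \(\Gin(t,w)\)\\
\midrule
opening & \(R_k\) & \((R_k+2t)\,b_{0,r}(w)\), with \(r=(1-\vartheta)R_k+\vartheta R_{k-1}\)\\
room \(i\) & \(T_{k-1}\) & \(G_{k-1}^{R_k+2t_0}(t-t_0,\,w-z_{i-1})\), built from \(\omega_i\)\\
transfer \(i\) & \(R_k\) & \((R_k+2t)\,b_{z,r}(w)\), with \(z=(1-\vartheta)(z_{i-1}+\xi_i)+\vartheta z_i\)\\
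 & & \quad and \(r=(1-\vartheta)R_{k-2}+\vartheta R_{k-1}\)\\
sealing & \(S_k\) & \((H+2t-a)\,b_{e,R_{k-1}}(w)\)\\
\bottomrule
\end{tabular}
\end{center}
\end{defin}

The depth \(R_k+2t_0\) handed to a room lies in \([R_{k-1},3T_k]\), so the recursion is legitimate.
The next result shows that the bounds do not deteriorate with the level.

\begin{prop}[Properties of the valleys]\label{prop:valley}
There are universal constants \(c_0>0\) and \(C_2,C_3,\dots\) such that the following hold for \(G=G_k^H\), for all \(k\), \(H\) and all data.
\begin{enumerate}
\item \(G\) is \(C^\infty\). It agrees to infinite order with \((H+2t)b_{0,R_k}\) at \(t=0\), and with \((H+2t)b_{e,R_{k-1}}\) at \(t=T_k\).
\item \(0\leq G\leq H+2t\), and \(G=0\) for \(\|w\|\geq2R_k\). If \(k\geq1\), then after the opening \(\Gin=0\) for \(\|w\|\geq\frac34R_k\).
\item \(\|\nabla^iG\|\leq C_i\) for all \(i\geq2\).
\item \(\|\nabla(t-G)\|\geq c_0\).
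\end{enumerate}
\end{prop}
\begin{proof}
We use induction on \(k\).
Assertions (i) and (ii) are clear for \(k=0\), so in proving them let \(k\geq1\).

(i) All derivatives of \(\sigma\) vanish at \(0\) and \(1\).
By this and the induction hypothesis, at each junction both adjacent formulas agree to infinite order with
\[
	(H-R_k)b_{0,R_k}+(R_k+2t)b_{z,r}
\]
for a constant pair \((z,r)\).
The pair is \((z_{i-1},R_{k-1})\) at the start of room \(i\), \((z_{i-1}+\xi_i,R_{k-2})\) at its end, and \((e,R_{k-1})\) at the start of the sealing.
The expressions at \(t=0\) and \(t=T_k\) follow in the same way.

(ii) Outside the rooms, the heights of the two walls are nonnegative and add up to \(H+2t\).
In a room, induction gives \(0\leq\Gin\leq R_k+2t\).
After the opening, \(\Gin(t,\cdot)\) vanishes outside a ball of radius \(2R_{k-1}\) whose center has norm at most \(R_k/2+R_{k-1}/2\).
By Lemma \ref{lem:scales}(i), this ball lies in \(B(0,\frac34R_k)\).

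For (iii) and (iv), we first treat level \(0\) and the phases other than rooms.
There \(G\) has the form considered in Lemma \ref{lem:nostat}, with \(R=R_k\), and with \(a=0\) at level \(0\).
We check the hypotheses of Lemmas \ref{lem:smooth} and \ref{lem:nostat} with universal constants.

\emph{Motion.}
Each such phase has length at least \(R_k\), all radii are at most \(R_k\), and centers and radii change by at most \(2R_k\).
Their \(j\)-th derivatives are therefore \(O(R_k^{1-j})\), hence \(O(r^{1-j})\), for \(j\geq1\).

\emph{Heights.}
In a transfer, the inner wall has height at most \(3T_k\leq R_{k-2}^2\) and radius at least \(R_{k-2}\).
Every other wall has height at most \(H+2T_k\leq5T_{k+1}\leq R_{k-1}^2\) and radius at least \(R_{k-1}\).
Heights are affine in \(t\) with slope \(0\) or \(2\), except in the sealing.
There they have an additional term whose \(j\)-th derivative is \(O(HS_k^{-j})\), and \(S_k\geq R_k\).
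So Lemma \ref{lem:smooth} applies to each wall.

\emph{Steepness.}
Conditions (i) and (ii) of Lemma \ref{lem:nostat} hold by construction and by the location of the inner wall found above.
The speed bound in condition (iii) was just verified.
Outside the sealing, \(a'=0\) and \(h\geq R_k\geq r\).
In the sealing, \(h\geq2t\geq T_k\) and \(r=R_{k-1}\), while by Lemma \ref{lem:scales}
\[
	|a'|\,r\leq\frac{3\|\sigma'\|_\infty T_{k+1}R_{k-1}}{R_{k+1}}\leq3\|\sigma'\|_\infty T_k.
\]
So Lemma \ref{lem:nostat} applies.

This gives (iii) and (iv) in these phases, and we take the resulting constants as \(C_i\) and \(c_0\leq1\).
It remains to consider a room.
Where \(\|w\|<R_k\), the function \(G\) is a translate of a valley of level \(k-1\) plus a constant, so (iii) and (iv) hold by induction with the same constants.
Where \(\|w\|>\frac34R_k\), we have \(G=(H-R_k)b_{0,R_k}\).
This wall has already been bounded, and \(\partial_t(t-G)=1\).
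\end{proof}

\subsection{Closing the valley}

We now add an entrance and an end to the valley of level \(J\).
Write \(R=R_J\) and \(r=R_{J-1}\), let \(G=G_J^R\), and let \(e\) be its exit.
With this choice of \(H\), the outer wall has height zero.
Define
\[
	q(\tau)=\tau^2\sigma(\tau),\qquad
	h_-(t)=(R+2t)\,\sigma(1+2t/R),
\]
\[
	h_+(t)=R+2\int_0^t\Bigl(1-\sigma\bigl(\tfrac{\tau-5T}r\bigr)\Bigr)d\tau.
\]
The hard instance is the random function on \(\R\times\R^7\) given by
\begin{equation}\label{eq:F}
	F(t,w)=q(\|w\|-R+1)+q(|t|-6T)+
	\begin{cases}
		-t+h_-(t)(1-b_{0,R}(w)) & t\leq0,\\
		t+R-G(t,w) & 0\leq t\leq T,\\
		t+R-h_+(t)\,b_{e,r}(w) & t\geq T.
	\end{cases}
\end{equation}

\begin{prop}[Properties of the hard instance]\label{prop:F}
After enlarging the universal constants \(C_i\), and for a universal constant \(C\), the following hold for all data.
\begin{enumerate}
\item \(F\) is \(C^\infty\), and \(\|\nabla^iF\|\leq C_i\) for all \(i\geq2\).
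\item \(F(0)=0\), and \(F\) attains a minimum, with \(-6T\leq\min F\leq-5T\).
\item If \(F(t,w)<-T\), then \(t>T\) and \(\|w-e\|<2r\).
\item If \(F(x)\geq-4T\), then \(\|\nabla F(x)\|\geq c_0\) and \(F(x)+4T\leq CT\|\nabla F(x)\|^2\).
\end{enumerate}
\end{prop}
\begin{proof}
(i) The three pieces match to infinite order by Proposition \ref{prop:valley}(i).
We have \(0\leq h_-\leq R\) for \(t\leq0\) and \(h_+\leq R+10T+2r\leq r^2\).
For \(j\geq1\), \(h_-^{(j)}=O(R^{1-j})\) and \(h_+^{(j)}=O(r^{1-j})\).
Thus Lemma \ref{lem:smooth} and Proposition \ref{prop:valley}(iii) bound the derivatives of the three pieces.
Since \(q\) vanishes for \(\tau\leq0\) and equals \(\tau^2\) for \(\tau\geq1\), the derivatives of order at least two of the first two terms are also bounded uniformly.

(ii) and (iii).
For \(t\leq0\) we have \(F\geq0\).
For \(0\leq t\leq T\), Proposition \ref{prop:valley}(ii) gives \(F\geq-t\geq-T\).
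For \(t\geq T\) we have \(F>0\) unless \(\|w-e\|<2r\).
This proves (iii).

For \(t\geq T\) we also have \(F\geq m(t)\), where \(m(t)=t+R-h_+(t)\).
The function \(m\) equals \(-t\) up to \(5T\), stays within \(r\) of \(-5T\) on \([5T,5T+r]\), and increases afterwards.
Finally, \(F\) is coercive, \(F(0)=0\) and \(F(5T,e)=-5T\).

(iv) Where \(\|w\|\geq R-1\), each of the three pieces in \eqref{eq:F} depends on \(w\) only through \(\|w\|\) and is nondecreasing in it, by Proposition \ref{prop:valley}(ii).
So the first term of \eqref{eq:F} does not decrease the norm of the gradient, and
\begin{equation}\label{eq:radial}
	\|\nabla_wF\|\geq q'(\|w\|-R+1).
\end{equation}
We now bound the gradient from below in each range of \(t\).
\begin{itemize}[leftmargin=*]
\item If \(t\leq0\), then \(\partial_tF\leq-1\) for \(\|w\|\leq R\), and \(\|\nabla_wF\|\geq2\) otherwise.
\item If \(0\leq t\leq5T\), then \(\|\nabla F\|\geq c_0\). For \(t\leq T\) this is Proposition \ref{prop:valley}(iv). For \(t\geq T\) it is Lemma \ref{lem:nostat} with \(a=0\), after decreasing \(c_0\) if needed.
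\item If \(t\geq5T+r\), then \(\partial_tF\geq1\).
\item If \(5T\leq t\leq5T+r\), write \(b=b_{e,r}(w)\). When \(b\leq1/4\) we have \(\partial_tF\geq1/2\). When \(b>1/4\), \eqref{eq:steep} gives \(h_+(1-b)\leq r\|\nabla F\|/2\). Then \(\|\nabla F\|\leq1\) would imply \(F=m+h_+(1-b)\leq-5T+2r<-4T\).
\end{itemize}
With \(c_0\leq1/2\), this proves the first inequality.

For the second, let \(\tau=|t|-6T\).
Then \(|\partial_tF|\geq q'(\tau)\), because \(h_-\) and \(h_+\) are constant where \(\tau\geq0\).
Moreover, \(q+\max\{\cdot,0\}\leq2+(q')^2\) on \(\R\), and each of the three pieces is at most \(|t|+R\).
Together with \eqref{eq:radial}, this gives \(F\leq7T+4+\|\nabla F\|^2\).
The claim follows from \(\|\nabla F\|\geq c_0\).
\end{proof}

\section{Complexity results}\label{sec:results}

\subsection{The cost of finding the exit}

Consider the following \emph{game of level \(k\)}.
The depth \(H\) is known and the data of \(G_k^H\) are hidden.
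A move is either a \emph{query}, which returns all derivatives of \(G_k^H\) at a chosen point, or a \emph{guess} \(y\in\R^7\).
A guess wins if \(\|y-e\|\leq5R_{k-1}\); otherwise the player learns only that it is wrong.
Let \(W\in\{1,2,\dots,\infty\}\) be the index of the first winning move.

\begin{prop}[No shortcut to the exit]\label{prop:game}
For all \(k\geq0\), all \(H\in[R_k,3T_{k+1}]\) and every randomized strategy,
\[
	\E\bigl[\min\{W,N_k\}\bigr]\geq(1-\delta_k)N_k,
	\qquad\text{where }\delta_k=\sum_{j=1}^kN_j\pi_j.
\]
\end{prop}
\begin{proof}
By averaging over the seed, it suffices to treat deterministic strategies.
We may assume that the strategy never stops and is defined for every sequence of answers.
For \(k=0\) the claim is \(W\geq1\).
Let \(k\geq1\) and \(n=n_k\), and assume the claim at level \(k-1\).
A time common to two phases is assigned to the earlier one.

\emph{Step 1: touching moves.}
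We say that a query \((t,w)\) \emph{touches} in each of the following cases:
\begin{itemize}[leftmargin=*]
\item it is in room \(i\) and \(\|w-z_{i-1}\|\leq2R_{k-1}\);
\item it is in a transfer and \(\|w-z(t)\|\leq2r(t)\);
\item it is in the sealing and \(\|w-e\|\leq2R_{k-1}\).
\end{itemize}
A guess touches if it wins.
A guess, or a query after the opening, that does not touch receives the \emph{blank} answer.
This is ``wrong'' for a guess, and the derivatives of \(a\,b_{0,R_k}\) for a query.
Blank answers do not depend on the data.

Call a time in a transfer \emph{early} if \(\vartheta\leq R_{k-2}/R_{k-1}\), and \emph{late} otherwise.
At early times \(r\leq2R_{k-2}\) and \(\vartheta\leq1/10\), so a touch in transfer \(i\) implies
\begin{equation}\label{eq:early}
	\Bigl\|\frac{w-\vartheta z_i}{1-\vartheta}-z_{i-1}-\xi_i\Bigr\|\leq5R_{k-2}.
\end{equation}
At late times \(r\leq2\vartheta R_{k-1}\), so a touch in transfer \(i\) implies
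\begin{equation}\label{eq:late}
	\Bigl\|\frac{w-(1-\vartheta)(z_{i-1}+\xi_i)}{\vartheta}-z_i\Bigr\|\leq4R_{k-1}.
\end{equation}

\emph{Step 2: a simulated play.}
We run the strategy through \(n\) consecutive \emph{epochs}.
In epoch \(m\), a move is \emph{distant} if it is a guess, or a query made later than the early part of transfer \(m\).
Distant moves receive the blank answer, whether or not it is true.
All other moves receive the true answer.
Epoch \(m\) ends after \(N_{k-1}\) moves, or just after a touch in the early part of transfer \(m\), whichever comes first.

Let \(\ell_m\) be the number of moves in epoch \(m\).
Note that epochs \(1,\dots,m\) are determined by \(z_1,\dots,z_m\) and \(\omega_1,\dots,\omega_m\).

Let \(\mathcal A\) be the event that some distant move of the simulated play touches.
Outside \(\mathcal A\) all answers are true.
The actual play then coincides with the simulated one for \(\ell_1+\dots+\ell_n\) moves, and none of them wins.
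Since \(\ell_1+\dots+\ell_n\leq N_k\), it follows that
\begin{equation}\label{eq:split}
	\E\bigl[\min\{W,N_k\}\bigr]\geq\sum_{m=1}^n\E[\ell_m]-N_k\Prob(\mathcal A).
\end{equation}

\emph{Step 3: epochs are long.}
Fix \(m\) and condition on all the data except \(\omega_m\).
This fixes the first \(m-1\) epochs.
Epoch \(m\) then defines a strategy for the game of level \(k-1\) with data \(\omega_m\), move for move, as follows.
\begin{itemize}[leftmargin=*]
\item A query in room \(m\) is answered by the corresponding translated query.
\item A query in the early part of transfer \(m\) becomes the guess \(\frac{w-\vartheta z_m}{1-\vartheta}-z_{m-1}\). If this guess is wrong, then by \eqref{eq:early} the query does not touch, and its answer is blank.
\item Any other move has an answer that does not depend on \(\omega_m\). It is replaced by an arbitrary query.
\end{itemize}
Let \(W_m\) be the winning time of this strategy.
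No touch in the early part of transfer \(m\) occurs before move \(W_m\), so \(\ell_m\geq\min\{W_m,N_{k-1}\}\).
By induction,
\begin{equation}\label{eq:long}
	\E[\ell_m]\geq(1-\delta_{k-1})N_{k-1}.
\end{equation}

\emph{Step 4: distant moves rarely touch.}
Fix \(m\).
Consider the \(N_{k-1}\) moves that the strategy would make from the start of epoch \(m\) if the queries in the early part of transfer \(m\), like the distant moves, always received the blank answer.
The moves of epoch \(m\) are an initial segment of this list.
The list is determined by \(z_1,\dots,z_{m-1}\) and \(\omega_1,\dots,\omega_m\).

Condition on these variables and take a distant move in the list.
We claim that there is an index \(i\geq m\), determined by the move, with the following property: a touch forces \(z_i\) into a ball of radius \(5R_{k-1}\) whose center is a function of the data other than \(z_i\).
Indeed:
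\begin{itemize}[leftmargin=*]
\item in the late part of transfer \(i\), this is \eqref{eq:late};
\item in room \(i+1\), it is the definition of a touch;
\item in the early part of transfer \(i+1\), it is \eqref{eq:early} with \(i+1\) in place of \(i\);
\item for the sealing and for guesses, it holds with \(i=n\).
\end{itemize}
The point \(z_i\) is uniform in \(B(0,R_k/2)\) and independent of all other data.
So the move touches with probability at most \((10R_{k-1}/R_k)^7=\pi_k\).
A union bound over the \(n\) lists gives \(\Prob(\mathcal A)\leq N_k\pi_k\).

Inserting this and \eqref{eq:long} into \eqref{eq:split} yields the lower bound \((1-\delta_{k-1}-N_k\pi_k)N_k=(1-\delta_k)N_k\).
\end{proof}

\begin{thm}[Hardness of descent]\label{thm:descent}
There is a universal constant \(c_*>0\) with the following property.
If \(c_*T\geq1\), then every randomized algorithm that makes at most \(c_*T\) calls to the full oracle of the random function \(F\) in \eqref{eq:F} satisfies
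\[
	\Prob\bigl(F(\hat x)<-T\bigr)\leq\tfrac1{10}.
\]
\end{thm}
\begin{proof}
Let \(c_*=1/(8\bar T^{5/4})\).
Then \(c_*T\geq1\) ensures that \(F\) is defined, and \(c_*T+1\leq N_J/2\) by Lemma \ref{lem:scales}(iii).

We turn the algorithm into a strategy for the game of level \(J\).
A call at \(t<0\) has a known answer.
A call at \(t\in[0,T]\) is answered with one query.
A call at \((t,w)\) with \(t>T\) becomes the guess \(w\); if the guess is wrong, then \(b_{e,r}\) vanishes near \(w\) and the answer is known.
The last move is to guess the \(w\)-component of \(\hat x\).

By Proposition \ref{prop:F}(iii), \(F(\hat x)<-T\) implies \(W\leq N_J/2\).
Markov's inequality for \(N_J-\min\{W,N_J\}\) and Proposition \ref{prop:game} give
\(
	\Prob(W\leq N_J/2)\leq2\delta_J\leq1/10.
\)
\end{proof}

The probability in Theorem \ref{thm:descent} is over both the data and the seed.
By averaging, for each algorithm the same bound holds for some fixed value of the data.
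The results below follow from this.
We prove them for \(d=8\); for \(d>8\), use functions of the first eight coordinates.

\subsection{Stationary points}

\begin{thm}[Complexity of finding stationary points]\label{thm:stat}
For each integer \(p\geq1\) there is \(c_p>0\) with the following property.
Let \(d\geq8\), let \(L,\Delta,\varepsilon>0\), and suppose that
\[
	Q=c_p\,\Delta\,L^{1/p}\,\varepsilon^{-(p+1)/p}\geq1.
\]
For every randomized algorithm that makes at most \(Q\) calls to the full oracle, there is \(f\in C^\infty(\R^d)\) such that \(\nabla^pf\) is \(L\)-Lipschitz, \(f(0)-\min f\leq\Delta\), and
\[
	\Prob\bigl(\|\nabla f(\hat x)\|\leq\varepsilon\bigr)\leq\tfrac1{10}.
\]
\end{thm}
\begin{proof}
Set
\[
	\eta=\frac{2\varepsilon}{c_0},\qquad
	\alpha=\Bigl(\frac L{\eta\,C_{p+1}}\Bigr)^{1/p},\qquad
	T=\frac{\alpha\Delta}{6\eta},\qquad
	f(x)=\frac\eta\alpha F(\alpha x),
\]
and define \(c_p\) by \(Q=c_*T\).
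This constant depends only on \(p\).
By Proposition \ref{prop:F}(i) and (ii), \(\|\nabla^{p+1}f\|\leq L\) and \(f(0)-\min f\leq\Delta\).
If \(\|\nabla f(\hat x)\|\leq\varepsilon\), then \(\|\nabla F(\alpha\hat x)\|<c_0\), and so \(F(\alpha\hat x)<-4T\) by Proposition \ref{prop:F}(iv).
Theorem \ref{thm:descent} now applies.
\end{proof}

\subsection{Ill conditioning}

In the hard instance, all points with small gradient lie near the bottom.
Flattening the bottom therefore produces a PL function, all of whose stationary points are global minimizers.

\begin{thm}[Complexity under the PL inequality]\label{thm:PL}
There is a universal constant \(c>0\) with the following property.
Let \(d\geq8\), let \(L,\mu>0\), and suppose that \(cL/\mu\geq1\).
For every randomized algorithm that makes at most \(cL/\mu\) calls to the first-order oracle, there is a \(\mu\)-PL function \(\func{f}\) on \(\R^d\) with \(L\)-Lipschitz gradient such that
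\[
	\Prob\Bigl(f(\hat x)-\min f\leq\tfrac12\bigl(f(0)-\min f\bigr)\Bigr)\leq\tfrac1{10}.
\]
\end{thm}
\begin{proof}
Let \(\Theta\) vanish on \((-\infty,0]\) and have derivative \(\Theta'(\tau)=\min\{1,\tau/(4T)\}\) for \(\tau\geq0\).
Set \(\tilde F=\Theta(F+4T)\).
Then \(\min\tilde F=0\) and \(\tilde F(0)=2T\).
Since \(\Theta(3T)=9T/8\), the inequality \(\tilde F(x)\leq\frac12\tilde F(0)\) implies \(F(x)<-T\).

\emph{Smoothness.}
The gradient \(\nabla\tilde F=\Theta'(F+4T)\nabla F\) is locally Lipschitz.
On \(\{F\leq0\}\) we have \(\|\nabla F\|^2\leq2C_2(F-\min F)\leq12C_2T\), and on the complement \(\Theta'(F+4T)=1\).
Hence \(\nabla\tilde F\) is Lipschitz with constant \(C_2+12C_2T/(4T)=4C_2\).

\emph{PL inequality.}
Let \(\tau=F+4T\) and use Proposition \ref{prop:F}(iv).
If \(0\leq\tau\leq4T\), then
\[
	\|\nabla\tilde F\|^2\geq\frac{c_0^2\tau^2}{16T^2}=\frac{c_0^2}{2T}\,\tilde F.
\]
If \(\tau\geq4T\), then \(\|\nabla\tilde F\|^2=\|\nabla F\|^2\geq\tau/(CT)\geq\tilde F/(CT)\).
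If \(\tau\leq0\), then \(\tilde F=0\).
So \(\|\nabla\tilde F\|^2\geq\tilde F/(C'T)\) everywhere, for a universal constant \(C'\).

Now take \(T=L/(8C_2C'\mu)\) and \(f=\frac L{4C_2}\tilde F\), which has the required properties.
A first-order call to \(f\) is answered by one call to \(F\).
Theorem \ref{thm:descent} gives the claim with \(c=c_*/(8C_2C')\).
\end{proof}

\subsection{DRS and ADMM}

A proximal step is not a local operation, so the previous theorems do not apply to it directly.
We use instead an instance whose envelope \(\DRE\) is the hard function.

\begin{thm}[Complexity of the proximal oracle]\label{thm:DRS}
There is a universal constant \(c>0\) with the following property.
Let \(d\geq8\) and \(\gamma>0\), and consider any randomized algorithm that makes at most \(Q\) calls to the proximal oracle with stepsize \(\gamma\).
\begin{enumerate}
\item
	Let \(\Delta,\varepsilon>0\) and \(Q=c\Delta/(\gamma\varepsilon^2)\geq1\).
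	There is an instance of \eqref{eq:P} with \(\DRE(0)-\min\varphi\leq\Delta\) such that
	\[
		\Prob\bigl(\dist(0,\partial\varphi(\hat x))\leq\varepsilon\bigr)\leq\tfrac1{10}.
	\]
\item
	Let \(\mu>0\) and \(Q=c/(\gamma\mu)\geq1\).
	There is an instance of \eqref{eq:P} in which \(\varphi\) is \(\mu\)-PL and
	\[
		\Prob\Bigl(\varphi(\hat x)-\min\varphi\leq\tfrac12\bigl(\DRE(0)-\min\varphi\bigr)\Bigr)\leq\tfrac1{10}.
	\]
\end{enumerate}
In both instances Assumption \ref{ass:DRS} holds for every \(L>0\), and \(\varphi_2\) has \(\frac1\gamma\)-Lipschitz gradient.
\end{thm}
\begin{proof}
Given a function \(f\) with a minimizer and with \(\frac1{2\gamma}\)-Lipschitz gradient, let \(g\) be as in Lemma \ref{lem:inverse}.
Set \(\varphi_1=0\) and \(\varphi_2=g\).
In (DRS) we then have \(u=s\) and \(v=s-\gamma\nabla f(s)\), and so \(\DRE=f\) and \(\min\varphi=\min f\).
Each proximal call is answered by at most one first-order call to \(f\).
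The algorithm thus becomes a first-order algorithm for \(f\).

(i) Choose \(f\) by Theorem \ref{thm:stat}, with \(p=1\), Lipschitz constant \(\frac1{2\gamma}\) and tolerance \(2\varepsilon\).
Write \(\hat x=s-\gamma\nabla f(s)\), so that \(\nabla\varphi(\hat x)=\nabla f(s)\).
If \(\|\nabla\varphi(\hat x)\|\leq\varepsilon\), then \(\|\hat x-s\|\leq\gamma\varepsilon\), and hence \(\|\nabla f(\hat x)\|\leq\frac32\varepsilon\).
This has probability at most \(1/10\).

(ii) Choose \(f\) by Theorem \ref{thm:PL}, with Lipschitz constant \(\frac1{2\gamma}\).
Every point has the form \(x=s-\gamma\nabla f(s)\), and
\[
	2\mu\bigl(\varphi(x)-\min\varphi\bigr)\leq2\mu\bigl(f(s)-\min f\bigr)\leq\|\nabla f(s)\|^2=\|\nabla\varphi(x)\|^2.
\]
So \(\varphi\) is \(\mu\)-PL.
The claim follows because \(f\leq\varphi\).
\end{proof}

Both bounds match the rates obtained from Fact \ref{fact:DRS}.
They apply in particular to the linesearch DRS and ADMM of \cite{TSP} with Nesterov, Broyden, BFGS or Anderson directions, and with any memory.

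\section{Conclusions}\label{sec:concl}

On nonconvex problems in eight variables, no algorithm improves on gradient descent, DRS or ADMM in the worst case by more than a constant factor.
This remains true under the PL inequality, for reducing the gap by a constant factor.
A global advantage of quasi-Newton directions must therefore come from further structure, such as convexity or higher-order smoothness.
Low dimension and unlimited memory are not enough.

Several questions are left open.
The complexity of \eqref{eq:S} is unknown for \(3\leq d\leq7\).
Our instances have diameter of order \(\Delta/\varepsilon\), so they do not settle the problem on the unit cube.
Theorem \ref{thm:PL} does not include the factor \(\log(1/\varepsilon)\) that is known to be necessary in high dimension \cite{YFL}.
Theorem \ref{thm:DRS} is for a fixed stepsize.
Finally, it would be interesting to find instances on which the lower bounds take effect at moderate accuracy.

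\appendix
\section{Auxiliary results}\label{sec:app}

The following inversion of the Moreau envelope is classical, cf.\ \cite[\S1.G]{RW}.
We include the short proof.

\begin{lem}\label{lem:inverse}
Suppose that \(f\) has a minimizer and \(\frac1{2\gamma}\)-Lipschitz gradient, and let
\[
	g(x)=\max_s\Bigl\{f(s)-\tfrac1{2\gamma}\|s-x\|^2\Bigr\}.
\]
Then \(g\geq f\), \(\min g=\min f\), and \(\nabla g\) is \(\frac1\gamma\)-Lipschitz.
Moreover, \(P(s)=s-\gamma\nabla f(s)\) is a bijection of \(\R^d\), and
\[
	\prox_{\gamma g}(s)=\{P(s)\},\quad
	g(P(s))=f(s)-\tfrac\gamma2\|\nabla f(s)\|^2,\quad
	\nabla g(P(s))=\nabla f(s).
\]
\end{lem}
\begin{proof}
Since \(\gamma\nabla f\) is a \(\frac12\)-contraction, \(P\) is a bijection with \(2\)-Lipschitz inverse.
The problem defining \(g(x)\) is strongly concave, and its maximizer is \(s=P^{-1}(x)\).
This gives the formula for \(g(P(s))\).
Danskin's theorem gives \(\nabla g(x)=(s-x)/\gamma=\nabla f(P^{-1}(x))\), which is \(\frac1\gamma\)-Lipschitz.

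For all \(x\) and \(s\) we have \(g(x)+\frac1{2\gamma}\|x-s\|^2\geq f(s)\), with equality exactly when \(x=P(s)\).
This identifies the proximal mapping, and taking \(x=s\) gives \(g\geq f\).
At a minimizer of \(f\) the two functions agree, so \(\min g=\min f\).
\end{proof}

\end{document}
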